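\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}[theorem]
\numberwithin{equation}{section}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\nZ}{\mathbb{Z}}
\newcommand{\nA}{\mathbb{A}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\nW}{\mathbb{W}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\jac}{\mathfrak{j}_{R/A}}
\newcommand{\mjac}{\widetilde{\mathfrak{j}}_p}
\newcommand{\Jac}{\mathfrak{J}_R}
\newcommand{\RG}{\mathbf{R}\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\coker}{coker}
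\DeclareMathOperator{\height}{ht}

\begin{document}

\title[Jacobian test elements and symbolic powers]{Jacobian test elements and symbolic powers in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hochster and Huneke showed that the Jacobian ideal of a singular variety over a field controls the failure of the containment $I^{(hn)}\subseteq I^n$. We prove this over an arbitrary regular domain, and in particular in mixed characteristic. We first show that the Jacobian ideal annihilates the obstruction to splitting any finite extension. For a normal arithmetic variety we also use $p$-derivations to obtain an explicit ideal which has both properties and whose zero set is exactly the singular locus.
\end{abstract}

\maketitle

\section{Introduction}

We fix a regular Noetherian domain $A$, of any characteristic and not necessarily excellent. By a {\em variety over $A$} we mean a finitely generated torsion-free $A$-algebra $R$ whose generic fiber is geometrically reduced and equidimensional. Write $R=A[x_1,\dots,x_N]/\mf{a}$ and let $c$ be the height of $\mf{a}$. The {\em Jacobian ideal} $\jac\subseteq R$ is generated by the $c\times c$ minors of the matrix with rows $(\partial_1f,\dots,\partial_Nf)$, $f\in\mf{a}$.

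We call $R$ {\em arithmetic} if $A=\nZ$, or if $A=W(k)$ is the ring of Witt vectors of a perfect field of positive characteristic. For a prime number $p$ not invertible in $A$, let $\varphi$ be the Frobenius lift on $A[x]$ with $\varphi(x_i)=x_i^p$, and put $\delta f=(\varphi(f)-f^p)/p$. The {\em mixed Jacobian ideal} $\mjac\subseteq R$ is generated by $p$ and the $c\times c$ minors of the matrix of Hochster and Jeffries \cite{HJ} (see also \cite{Saito}), whose rows are
$$\bigl(\delta f,\ (\partial_1f)^p,\dots,(\partial_Nf)^p\bigr),\qquad f\in \mf{a}.$$
We combine these ideals by setting
$$\Jac:=\sum_{p}\ \sum_{t\geq 0}\ (\jac:p^t)\cdot(\mjac)^{t}\ \supseteq\ \jac .$$
The ideal $\jac$ defines the locus where $R$ is not smooth over $A$, while $\Jac$ defines the locus where $R$ is not regular (Proposition \ref{p:sing}).

Our first theorem produces test elements. For a module-finite extension $R\subseteq T$, put
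$$\tau(T/R):=\{\phi(1)\mid \phi\in\Hom_R(T,R)\}.$$
This ideal is the annihilator of the obstruction to splitting $R\to T$, and it multiplies $IT\cap R$ into $I$ for every ideal $I$.

\begin{theorem}\label{t:split}
Let $R$ be a variety over $A$ and let $T$ be a module-finite extension of $R$. Then
$$\jac\subseteq \tau(T/R).$$
If $R$ is normal and arithmetic, then moreover $\mjac\subseteq \tau(T/R)^{[p]}+pR$ for every $p$ as above, and $\Jac\subseteq\tau(T/R)$.
\end{theorem}

Here $\mf{b}^{[p]}$ is generated by the $p$-th powers of the elements of $\mf{b}$. For $T$ birational over $R$ the first inclusion is the Lipman--Sathaye theorem on conductors \cite{LS}. For $R=A$ it is Andr\'e's direct summand theorem \cite{And18}, whose derived form \cite{Bha18} we use. Over a field of characteristic $p$, the Jacobian ideal is known to consist of test elements for tight closure \cite[Theorem 3.4]{HH02}. In mixed characteristic the closest results are those of Ma and Schwede \cite[Theorem E]{MS21} and of Ma, Schwede, Tucker, Waldron and Witaszek \cite[Section 4]{MSTWW}. They obtain test elements in a complete local ring by raising suitable elements to an unspecified power.

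The first inclusion is proved by a form of Lagrange interpolation. Its model is the identity $f'=\sum_i f/(x-b_i)$ for a polynomial $f=\prod_i(x-b_i)$, in which each summand is a test element after a flat base change. For the second inclusion we replace the linear factors by distinguished elements $\xi_i$ of a ring of Witt vectors, and use the congruence $\delta f\equiv\sum_i\delta(\xi_i)(f/\xi_i)^p$ modulo $p$.

Our second theorem concerns the symbolic powers $I^{(n)}=\bigcap_{\mf{p}\in\Ass(R/I)}(I^nR_{\mf{p}}\cap R)$. Let $h\geq1$ be an upper bound for the analytic spreads of the ideals $IR_{\mf{p}}$, $\mf{p}\in\Ass(R/I)$. Any upper bound for the heights of these primes will do. Ein, Lazarsfeld and Smith \cite{ELS} and Hochster and Huneke \cite{HH02} proved that $I^{(hn)}\subseteq I^n$ in regular rings containing a field. For a singular variety over a field, Hochster and Huneke proved $\jac^{n+1}I^{(hn)}\subseteq I^n$ whenever $I$ contains a nonzerodivisor. The exponent was lowered to $n$ in the settings of Takagi \cite{Tak} and Niu \cite{Niu}. Hochster and Huneke asked what happens in mixed characteristic \cite[p.~368]{HH02}. For regular rings this was answered by Ma and Schwede \cite{MS18} and in full by Murayama \cite{Mur}. To our knowledge the singular case has remained open, and the following theorem settles it.

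\begin{theorem}\label{t:symb}
Let $R$ be a variety over $A$, let $I\subseteq R$ be any ideal, and let $h$ be as above. Then for all $n\geq1$ and $l\geq0$,
$$\jac^{\,n}\cdot I^{(hn+ln)}\subseteq \bigl(I^{(l+1)}\bigr)^n,\qquad\text{and in particular}\qquad \jac^{\,n}\cdot I^{(hn)}\subseteq I^n.$$
If $R$ is normal and arithmetic, the same inclusions hold with $\Jac$ in place of $\jac$.
\end{theorem}

The case $R=A$ is the theorem for regular rings. The last statement shows that on a normal arithmetic variety a correction is needed only along the singular locus, however singular the fibers are. Besides Theorem \ref{t:split}, the proof needs the fact that these ideals annihilate the failure of flatness of big Cohen--Macaulay algebras. This fact also gives a mixed characteristic form of Takagi's subadditivity formula (Corollary \ref{c:subadd}).

Section 2 collects the results we quote and proves the statement on flatness. Theorem \ref{t:split} is proved in Section 3 and Theorem \ref{t:symb} in Section 4.

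\section{Jacobian ideals and big Cohen--Macaulay algebras}

We begin with elementary remarks. A finitely generated $A$-algebra $R$ is a variety if and only if there is a nonzerodivisor $g\in R$ such that $R[1/g]$ is smooth over $A$ of constant relative dimension. In that case $R$ is reduced and all minimal primes of $\mf{a}$ have height $c$, so the local rings of $R$ are equidimensional. Varieties and their Jacobian ideals are compatible with flat base change to another regular domain.

All our $\delta$-rings are $p$-torsion-free, so they are rings with a Frobenius lift $a\mapsto a^p+p\,\delta a$. One has
\begin{equation}\label{e:rules}
\delta(ab)\equiv a^p\delta b+b^p\delta a \pmod p,\qquad \delta(a+b)\equiv\delta a+\delta b\pmod{ab}.
\end{equation}
Thus, for an ideal $\mf{b}$ of a $\delta$-ring $S$, the map $\delta:\mf{b}\to S/(\mf{b},p)$ is {\em $p$-linear}: it is additive and $\delta(af)=a^p\delta f$. The same holds for $f\mapsto(\partial f)^p$ if $\partial$ is a derivation. If $P$ is a $\delta$-ring over $A=\nZ$ or $W(k)$, and $b\in P^N$, then Taylor's formula gives, for $f\in A[x]$,
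\begin{equation}\label{e:chain}
\delta(f(b))\equiv(\delta f)(b)+\sum_i(\partial_if)(b)^p\,\delta b_i\pmod p.
\end{equation}

\begin{proposition}\label{p:sing}
Let $R$ be an arithmetic variety and $\mf{q}$ a prime of $R$. Then $R_{\mf{q}}$ is regular if and only if $\Jac\not\subseteq\mf{q}$.
\end{proposition}

\begin{proof}
A prime number outside $\mf{q}$ contributes only $\jac R_{\mf{q}}$ to $\Jac R_{\mf{q}}$. So in residue characteristic zero this is the classical Jacobian criterion. Suppose $p\in\mf{q}$. By \cite[Theorem A]{HJ}, $R_{\mf{q}}$ is regular if and only if $\mjac\not\subseteq\mf{q}$. If $R_{\mf{q}}$ is not regular, then $\mf{q}$ contains both $\jac$ and $\mjac$, hence $\Jac$. If it is regular, then $\jac$ generates the unit ideal of $R_{\mf{q}}[1/p]$. Therefore $(\jac:p^t)(\mjac)^t\not\subseteq\mf{q}$ for large $t$.
\end{proof}

An algebra $B$ over a Noetherian local ring $(\sO,\mf{m})$ is {\em big Cohen--Macaulay} if $\mf{m}B\neq B$ and every system of parameters is a regular sequence on $B$. An element $\xi$ of a $\delta$-ring is {\em distinguished} if $\delta\xi$ is a unit. For a Witt vector $(a_0,a_1,\dots)$ over a perfect ring this means that $a_1$ is a unit. The {\em perfectoid} rings are the rings $B=W(C)/\xi$, where $C$ is perfect, $\xi$ is distinguished, and $C$ is complete with respect to the image of $\xi$. The ring $C=B^\flat$ is functorial in $B$. If $B\to B'$ is a map of perfectoid rings, then $B'=W(B'^\flat)/\xi$ \cite[Lemma 3.5 and Theorem 3.10]{BS}.

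For a domain $\sO$, we write $\sO^+$ for its absolute integral closure and $\widehat{\sO^+}$ for the $p$-adic completion of $\sO^+$. We shall use the following results.

\begin{theorem}\label{t:known}\
\begin{itemize}
\item[(1)] {\rm (\cite[Theorem 1.2]{Bha18})} If $S$ is a regular ring and $Y\to\Spec S$ is proper and surjective, then $S\to\RG(Y,\sO_Y)$ splits in the derived category $D(S)$.
\item[(2)] {\rm (\cite[Theorem 5.15]{HH92}, \cite[Corollary 5.17]{Bha20})} If $\sO$ is an excellent local domain of residue characteristic $p>0$, then the perfectoid ring $\widehat{\sO^+}$ is a big Cohen--Macaulay $\sO$-algebra.
\item[(3)] {\rm (\cite[Corollary C]{MMRS})} Let $\sO$ be a Noetherian domain with $p$ in its Jacobson radical, and let $J$ be an ideal generated by $h$ elements. Then the integral closure $\overline{J^{h+l}}$ is contained in $J^{l+1}\widehat{\sO^+}$ for all $l\geq0$.
\item[(4)] {\rm (\cite[Theorem G]{MS21})} If $\sO$ is a complete local domain of mixed characteristic, then every perfectoid big Cohen--Macaulay $\sO$-algebra maps, over $\sO$, to a perfectoid big Cohen--Macaulay $\sO^+$-algebra.
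\end{itemize}
\end{theorem}

In \cite{MS21} perfectoid algebras contain a compatible system of $p$-power roots of $p$. One reduces (4) to that case by Andr\'e's flatness lemma \cite[Theorem 7.14]{BS} followed by $\mf{m}$-adic completion. The completion is perfectoid by \cite[Proposition 2.2.1]{And20} and big Cohen--Macaulay by \cite[Corollary 8.5.3]{BH}.

Jacobian determinants will enter through a computation with Koszul complexes. Its last assertion is classical \cite{Wiebe}.

\begin{lemma}\label{l:koszul}
Let $g=g_1,\dots,g_e$ be a regular sequence in a ring $P$, put $B=P/(g)$, and let $f_j=\sum_i m_{ji}g_i$ for $j=1,\dots,c$. Denote the exterior generators of the Koszul complex $K(g)$ by $v_i$. Then the $P$-linear map
$$B=H_c(f;B)\xleftarrow{\ \sim\ }H_c(f,g;P)\longrightarrow H_c\bigl(g;P/(f)\bigr)$$
sends $1$ to the class of $(-1)^c\sum_{|H|=c}\det(m_H)\,v_H$, where $m_H$ is formed by the columns of $m$ indexed by $H$. In particular, if $e=c$, then the class of $\det m$ in $P/(f)$ is annihilated by $(g)$ and does not depend on the choice of $m$.
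\end{lemma}

\begin{proof}
Let $u_j$ be the exterior generators of $K(f)$. The element $\prod_j(u_j-\sum_i m_{ji}v_i)$ is a cycle of $K(f,g;P)$. Its image in $K(f;B)$ is $u_1\cdots u_c$, and its image in $K(g;P/(f))$ is the stated one.
\end{proof}

When $e=c$ we denote this class by $\det(f/g)\in P/(f)$.

A big Cohen--Macaulay algebra over a regular local ring is flat. The next proposition is a quantitative version of this fact. Part (1) is in the spirit of \cite[Theorem 3.4]{HH02} and \cite{Wang}. For part (2), compare the $p$-adic Kunz theorem of \cite{BIM}.

\begin{proposition}\label{p:tor}
Let $R$ be a variety over $A$, let $\mf{m}$ be a prime of $R$, and let $B$ be a big Cohen--Macaulay $R_{\mf{m}}$-algebra. Let $M\to M'$ be an injection of $R$-modules.
\begin{itemize}
\item[(1)] The ideal $\jac$ annihilates the kernel of $M\otimes_RB\to M'\otimes_RB$.
\item[(2)] If $R$ is arithmetic, $p\in\mf{m}$ and $B$ is perfectoid, then so does $\Jac$.
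\end{itemize}
\end{proposition}

\begin{proof}
Let $\mf{f}\subseteq B$ be the annihilator of the kernel, and put $S=A[x]$.

\begin{claim}\label{cl:fd}
The flat dimension of $B$ over $S$ is at most $c$.
\end{claim}

\begin{proof}[Proof of claim]
We may localize $S$ at the preimage of $\mf{m}$. The flat dimension $t$ is then finite, and $\Tor_t^S(S/Q,B)\neq0$ for some prime $Q$. Since $\Tor_t^S(-,B)$ is left exact, also $\Tor^S_t(\kappa(Q),B)\neq0$, and in particular $Q\supseteq\mf{a}$. This group is the $t$-th Koszul homology of $B_Q$ on a regular system of parameters of $S_Q$. The ideal $QR_{\mf{m}}$ contains part of a system of parameters of length $\height Q-c$, and this is a regular sequence on $B$. Depth sensitivity of the Koszul complex gives $t\leq c$.
\end{proof}

\begin{claim}\label{cl:minor}
Let $P\to B$ be a surjection of $S$-algebras whose kernel is generated by a regular sequence $g_1,\dots,g_e$. Let $f_1,\dots,f_c\in\mf{a}$ and write $f_j=\sum_i m_{ji}g_i$ in $P$. Then the image in $B$ of every $c\times c$ minor of $m$ lies in $\mf{f}$.
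\end{claim}

\begin{proof}[Proof of claim]
Take a free resolution $G\to B$ over $S$ and a map of complexes of $S$-modules $\gamma:G\to K(g;P)$ lifting the identity of $B$. By Claim \ref{cl:fd}, $\Omega=\coker(G_{c+1}\to G_c)$ is flat over $S$. Consider
$$B=H_c(f;B)\cong H_c\bigl(K(f;S)\otimes_SG\bigr)\longrightarrow H_c(R\otimes_SG)\subseteq R\otimes_S\Omega\longrightarrow K_c(g;B)=\textstyle\bigwedge^cB^e.$$
The last arrow is induced by $\gamma$; it is well defined because $K(g;B)$ has zero differential. As $\gamma$ is a quasi-isomorphism over $B$, the composite can be computed with $K(g;P)$ in place of $G$. By Lemma \ref{l:koszul} it is $b\mapsto\pm b\sum_H\det(m_H)v_H$. So multiplication by $\det(m_H)$ on $B$ factors $R$-linearly through the flat $R$-module $R\otimes_S\Omega$. The claim follows.
\end{proof}

For (1), apply Claim \ref{cl:minor} to $P=B[x]$ and $g_i=x_i-b_i$, where $b_i$ is the image of $x_i$ in $B$. The image of $m_{ji}$ in $B$ is $\partial_if_j$.

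For (2), write $B=W(B^\flat)/\xi$. The map $A\to B$ lifts to a $\delta$-homomorphism $A\to W(B^\flat)$. Choose lifts $b_i\in W(B^\flat)$ of the images of the $x_i$. Apply Claim \ref{cl:minor} to $P=W(B^\flat)[x]$ and the sequence $\xi,x_1-b_1,\dots,x_N-b_N$, writing
$$f_j=m_{j0}\,\xi+\sum_i m_{ji}(x_i-b_i),\qquad f_j(b)=m_{j0}\,\xi.$$
Again $m_{ji}$ maps to $\partial_if_j$ for $i\geq1$. By \eqref{e:rules} and \eqref{e:chain},
$$\delta f_j=\delta(\xi)\,m_{j0}^p-\sum_i\delta(b_i)\,m_{ji}^p\qquad\text{in }B/pB.$$
Hence every minor of the mixed Jacobian matrix is, modulo $p$, a combination of $p$-th powers of minors of such matrices $m$. Thus $\mjac B\subseteq\mf{f}+pB$ and $(\mjac)^tB\subseteq\mf{f}+p^tB$. Multiplying by $(\jac:p^t)$ and using (1), we land in $\mf{f}$. The other prime numbers are units in $B$, so $\Jac B\subseteq\mf{f}$.
\end{proof}

We record a consequence which is not needed later. Let $\widehat R$ be the completion of $R_{\mf{m}}$, let $B$ be a big Cohen--Macaulay $\widehat R$-algebra, and for $b\in B$ put $\tau_B(b)=\{\phi(b)\mid\phi\in\Hom_{\widehat R}(B,\widehat R)\}$. If $\widehat R$ is normal and Gorenstein and $B$ is an $\widehat R^+$-algebra, then $\tau_B(g^\lambda)$ is the test ideal of the pair $(\widehat R,\lambda\operatorname{div}g)$ defined in \cite{MS21}. So the following is an analogue of the subadditivity formula of \cite{Tak}.

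\begin{corollary}\label{c:subadd}
For all $b,b'\in B$ one has $\jac\cdot\tau_B(bb')\subseteq\tau_B(b)\,\tau_B(b')$. Under the hypotheses of Proposition \ref{p:tor}(2), the same holds for $\Jac$.
\end{corollary}

\begin{proof}
Let $E$ be the injective hull of the residue field of $\widehat R$. By Matlis duality, the kernel of $E\to E\otimes B$, $\eta\mapsto\eta\otimes b$, is $(0:_E\tau_B(b))$. Put $\mf{b}_t=\tau_B(b)+\mf{m}^t\widehat R$. Generators of $(0:_E\mf{b}_t)$ define an injection $\widehat R/\mf{b}_t\to E^{\oplus s}$, and the class of $b$ lies in the kernel of the induced map $B/\mf{b}_tB\to E^{\oplus s}\otimes B$. Hence $\jac\, b\subseteq\mf{b}_tB$, and so $\jac\,\tau_B(bb')\subseteq\mf{b}_t\,\tau_B(b')$. Now let $t\to\infty$. The proof for $\Jac$ is the same.
\end{proof}

\section{Test elements for finite extensions}

In this section we prove Theorem \ref{t:split}. We first treat the usual Jacobian ideal. The formula for a Jacobian determinant in Claim \ref{cl:lagrange} is familiar from the theory of traces of complete intersections \cite{SS}.

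\begin{proposition}\label{p:geom}
Let $R$ be a variety over $A$ and let $T$ be a module-finite extension of $R$. Then $\jac\subseteq\tau(T/R)$.
\end{proposition}

\begin{proof}
After renumbering the variables, it suffices to treat $\Delta=\det(\partial_if_j)_{i,j\leq c}$ with $f_1,\dots,f_c\in\mf{a}$. Put $A'=A[x_{c+1},\dots,x_N]$ and let $K$ be its fraction field. In this proof $x$ stands for $(x_1,\dots,x_c)$, and $S=A'[x]$.

Fix a minimal prime $\mf{p}$ of $R$ with $\Delta\notin\mf{p}$, and let $T_0$ be the quotient of $T$ by a prime lying over $\mf{p}$. We shall construct an $R$-linear map $\phi:T_0\to R$ such that $\phi(1)=\Delta$ in the field $L=R_{\mf{p}}$. This suffices. Indeed, $\phi(1)$ is killed by $\mf{p}$, so it vanishes at the other minimal primes. Since $R$ is reduced, the sum of these maps over all such $\mf{p}$ is a map $T\to R$ sending $1$ to $\Delta$.

The preimage of $\mf{p}$ in $S$ has height $c$ and does not contain $\Delta$, so it is locally generated by $f_1,\dots,f_c$. Thus $L$ is a localization of the \'etale $A'$-algebra $(S/(f))[1/\Delta]$, and is a finite separable extension of $K$, say of degree $e$. Extend its $e$ embeddings into $\overline K$ to $A'$-algebra maps $\sigma_1,\dots,\sigma_e:T_0\to\overline K$. Let $M$ be the finite extension of $K$ generated by their images, and put $b_i=\sigma_i(x)\in M^c$. The points $b_i$ are distinct.

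Let $\overline Z$ be an integral projective $A'$-scheme containing $Z=\Spec T_0$ as an open subset. Passing to the closure of a graph, we may assume that $x:Z\to\nA^c_{A'}$ extends to $\overline Z\to\nP^c_{A'}$. Since $Z\to\nA^c_{A'}$ is finite, $Z$ is the full preimage of $\nA^c_{A'}$. Let $Y$ be the reduced closure of the image of $(\sigma_1,\dots,\sigma_e):\Spec M\to\overline Z^{\,e}$. Then $Y\to\Spec A'$ is proper and surjective, with generic fiber $\Spec M$. Theorem \ref{t:known}(1) gives a splitting $\rho:\RG(Y,\sO_Y)\to A'$. Over $K$ it becomes a $K$-linear map $\rho:M\to K$ with $\rho(1)=1$.

Let $U_i\subseteq Y$ be the preimage of $Z$ under the $i$-th projection. Let $\Gamma_i$ be the intersection with $\nA^c_Y$ of the graph of the corresponding map $Y\to\nP^c_{A'}$. Then $\Gamma_i\cong U_i$ is closed in $\nA^c_Y$. It lies in the open subset $\nA^c_{U_i}$, where it is defined by the regular sequence $x-b_i$. Projection of the Koszul resolution onto its last term gives a morphism $\sO_{\Gamma_i}\to\sO[c]$ in the derived category of $\nA^c_{U_i}$. It extends to $\nA^c_Y$, because $\sO_{\Gamma_i}$ is the extension by zero of its restriction to $\nA^c_{U_i}$. We obtain a morphism in $D(S)$,
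$$T_0\longrightarrow\RG(\Gamma_i,\sO_{\Gamma_i})\longrightarrow\RG(\nA^c_Y,\sO)[c]=\RG(Y,\sO_Y)\otimes_{A'}S[c]\xrightarrow{\ \rho\otimes1\ }S[c].$$
Tensoring with $K(f;S)$ and taking $H_c$ yields an $R$-linear map
$$\phi_i:T_0=H_c(f;T_0)\longrightarrow S/(f)\longrightarrow R.$$

\begin{claim}\label{cl:lagrange}
One has $\sum_i\phi_i(1)=\pm\Delta$ in $L$.
\end{claim}

\begin{proof}[Proof of claim]
After tensoring with $K$, both $Y$ and $U_i$ become $\Spec M$. Let $\eta_i\in L\otimes_KM$ be the image of $\det(f/(x-b_i))\in M[x]/(f)$. By Lemma \ref{l:koszul}, the image of $\phi_i(1)$ in $L$ is $\pm(1\otimes\rho)(\eta_i)$, with a sign depending only on $c$. Evaluation at $b_1,\dots,b_e$ identifies $L\otimes_KM$ with $M^e$. The element $\eta_i$ is killed by $x-b_i$, so it vanishes at $b_j$ for $j\neq i$. Its value at $b_i$ is $\Delta(b_i)$. Therefore $\sum_i\eta_i=\Delta\otimes1$, and we conclude by applying $1\otimes\rho$.
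\end{proof}

Thus $\phi=\pm\sum_i\phi_i$ is the required map.
\end{proof}

The minors involving $\delta$ need two lemmas. In both of them $k$ is an algebraically closed field of characteristic $p$ and $W=W(k)$. The first projects a normal variety onto a hypersurface.

\begin{lemma}\label{l:proj}
Let $R=W[x]/\mf{a}$ be a normal variety over $W$ with $c\geq1$. Let $\mf{m}\ni p$ be a maximal ideal, let $\widehat R$ be the completion at $\mf{m}$, and put $d=N+1-c=\dim\widehat R$. For every $\lambda$ in a nonempty Zariski open subset of $\mathrm{GL}_N(k)$ there are affine coordinates $z_1,\dots,z_{c-1},y_1,\dots,y_d$ on $\nA^N_W$, vanishing at $\mf{m}$ and with linear part $\lambda$ modulo $p$, such that:
\begin{itemize}
\item[(1)] $\widehat R$ is finite over $D=W[[y]]$, and the kernel of $D\to\widehat R$ is generated by a prime element $F\notin pD$ with $F(0)\neq0$;
\item[(2)] there is $s\in D$ which is a nonzerodivisor on $\widehat R/p$ and satisfies $s\widehat R\subseteq D/F$.
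\end{itemize}
\end{lemma}

\begin{proof}
The scheme $X=\Spec R/p$ has pure dimension $d-1$. Since $R$ is normal, $X$ has no embedded points, and each component of $X$ contains a closed point $a_j$ at which $R$ is regular. The following cones in $\nA^N_k$ have dimension at most $d$: the cone over the points at infinity of $X$, the tangent spaces $T_{a_j}X$, and the closed cones spanned by the translates $X-a_j$. The kernel of a general linear map $y:\nA^N_k\to\nA^d_k$ meets them only at the origin. Then $y|_X$ is finite, and its scheme-theoretic fiber through $a_j$ is the reduced point $a_j$. By Nakayama's lemma the cokernel of $k[y]\to R/p$ is killed by some $s_0\in k[y]$ which vanishes at no $a_j$. Such an $s_0$ is a nonzerodivisor on $R/p$, and so on $\widehat R/p$.

Lift the coordinates to $W$ and translate them so that they vanish at $\mf{m}$. The ring $\widehat R/p$ is a direct factor of $(R/p)\otimes_{k[y]}k[[y]]$. So $\widehat R$ is finite over $D$, and $s_0$ kills the reduction modulo $p$ of $\coker(D\to\widehat R)$. By the determinant trick this cokernel is killed by an element $s$ congruent to a power of $s_0$ modulo $p$. This proves (2).

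As $R$ is excellent and normal, $\widehat R$ is a domain. The kernel of $D\to\widehat R$ is thus a prime of height one not containing $p$, generated by some $F$. There is $a\in(pW)^d$ with $F(a)\neq0$, and we replace $y$ by $y-a$.
\end{proof}

The second lemma is the main step. It is a version in families of the factorization of primitive Witt vectors over an algebraically closed valued field, due to Fargues and Fontaine \cite{FF}.

\begin{lemma}\label{l:factor}
Give $D=W[[y_1,\dots,y_d]]$ the $\delta$-structure with $\delta y_i=0$. Let $F\notin pD$ be a prime element with $F(0)\neq0$. Then there are a faithfully flat $\delta$-homomorphism $D\to P$ and a factorization $F=\xi_1\cdots\xi_e$ in $P$ such that each $P/\xi_i$ receives a $D$-algebra map from $(D/F)^+$.
\end{lemma}

\begin{proof}
Call a $k[[y]]$-algebra $C$ {\em good} if it is perfect, $(y)$-adically complete and faithfully flat. Recall that over a Noetherian ring, the limit of a surjective system of modules which are flat modulo the powers of an ideal is flat \cite[Tag 0912]{Stacks}. This has two consequences. First, if $C$ is perfect, $C\neq(y)C$ and $H_1(y;C)=0$, then the $(y)$-adic completion of $C$ is good. Second, if $C$ is good, then the $\delta$-homomorphism $D\to W(C)$ lifting $k[[y]]\to C$ is faithfully flat. We shall take $P=W(C)$ for a good $C$. Write $F(0)=up^e$ with $u\in W^\times$ and $e\geq1$.

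\begin{claim}\label{cl:factor}
There are a good $C$ and a factorization $F=\xi_1\cdots\xi_e$ in $W(C)$ in which each $\xi_i$ is distinguished and is nilpotent modulo $(p,y)$.
\end{claim}

\begin{proof}[Proof of claim]
Let $\nW_n\cong\nA^n_k$ be the scheme of Witt vectors of length $n$. We first check that the multiplication $\nW_n\times\nW_n\to\nW_n$ is flat. Over an algebraically closed field, the vectors $a$ of $p$-adic order $j$, $0\leq j\leq n$, form a set of dimension $n-j$. For each of them, the set of $b$ with a prescribed product $ab$ is empty or has dimension $j$. So all fibers have dimension at most $n$. As source and target are smooth, the map is flat. By composition and passage to the limit, the multiplication $\nW^e\to\nW$ of full Witt vectors is flat.

Pull this map back along the point $F\in\nW(k[[y]])$, and restrict to the affine open subset on which all $e$ factors are distinguished. We get a flat $k[[y]]$-algebra $C_0$ and a factorization $F=\xi_1\cdots\xi_e$ in $W(C_0)$. The fiber over $y=0$ is nonempty, since it contains $(up,p,\dots,p)$. At a geometric point of this fiber each $\xi_i$ has order at most one, and the orders add up to $e$. So all orders equal one, and the zeroth Witt component of $\xi_i$ is nilpotent modulo $(y)$. The perfection of $C_0$ is flat over the perfection of $k[[y]]$, hence over $k[[y]]$. We take for $C$ its $(y)$-adic completion.
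\end{proof}

\begin{claim}\label{cl:enlarge}
Let $C$ be as in Claim \ref{cl:factor} and let $\xi$ be one of the $\xi_i$. There is a map $C\to C'$ of good algebras such that $W(C')/\xi$ receives a $D$-algebra map from $(D/F)^+$.
\end{claim}

\begin{proof}[Proof of claim]
The ring $B=W(C)/\xi$ is a perfectoid $D/F$-algebra with $B^\flat=C$, and $B\neq(p,y)B$. Let $t_1,\dots,t_d\in D$ lift a system of parameters of $D/F$. For each $j\geq 0$ the sequence $t_1,\dots,t_j,F$ is regular on $W(C)$ by flatness. Hence so is $t_1,\dots,t_j,\xi$, and $H_1(t_1,\dots,t_j;B)=0$. This shows that $B$ is big Cohen--Macaulay. By Theorem \ref{t:known}(4) it maps to a perfectoid big Cohen--Macaulay $(D/F)^+$-algebra $B_1$. Put $C_1=B_1^\flat$. This is a perfect $C$-algebra with $W(C_1)/\xi=B_1$, and so $C_1\neq(y)C_1$.

Since $F(0)\neq0$, the sequence $y$ is a system of parameters of $D/F$, and is regular on $B_1$. Therefore
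$$H_2\bigl(p,y,\xi;W(C_1)\bigr)=H_2(p,y;B_1)=0.$$
It follows that $\xi$ acts injectively on $H_1(p,y;W(C_1))=H_1(y;C_1)$. It also acts nilpotently, so this module is zero. Thus the $(y)$-adic completion $C'$ of $C_1$ is good, and $W(C')/\xi$ is a $B_1$-algebra.
\end{proof}

The properties obtained in the two claims persist under maps of good algebras. Applying Claim \ref{cl:enlarge} to $\xi_1,\dots,\xi_e$ in turn proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:split}]
The first assertion is Proposition \ref{p:geom}. Let $R$ be normal and arithmetic, and write $\tau=\tau(T/R)$. It is enough to prove $\mjac\subseteq\tau^{[p]}+pR$. For then $(\mjac)^t\subseteq\tau+p^tR$, and so $(\jac:p^t)(\mjac)^t\subseteq\tau+\jac=\tau$. We may assume $c\geq1$, since otherwise $\jac=R$.

For a flat $R$-algebra $R'$ one has $\Hom_R(T,R')=\Hom_R(T,R)\otimes_RR'$, and therefore
\begin{equation}\label{e:bc}
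\tau R'=\{\phi(1)\mid\phi\in\Hom_R(T,R')\}=\tau(T\otimes_RR'/R').
\end{equation}
Let $k$ now denote an algebraic closure of $A/p$. The map $A\to W=W(k)$ has geometrically regular fibers, is flat, and is faithfully flat modulo $p$. So base change preserves normality, and we may assume $A=W$. It suffices to prove the inclusion in the completion $\widehat R$ at a maximal ideal containing $p$. Put $\mf{t}=\tau^{[p]}\widehat R+p\widehat R$ and fix $f_1,\dots,f_c\in\mf{a}$.

Take coordinates $(z,y)$ and $D,F,s$ as in Lemma \ref{l:proj}, and write $\widehat R=D[z]/\mf{b}$. Until the last paragraph of the proof, $\delta$ denotes the $\delta$-structure on $D[z]$ with $\delta y_i=\delta z_i=0$. We shall show that $\mf{t}$ contains
$$\Delta:=\det\bigl(\delta f_j,\ (\partial f_j/\partial z_1)^p,\dots,(\partial f_j/\partial z_{c-1})^p\bigr)_{j=1,\dots,c}.$$

Take $P$, $\xi_i$ and maps $\sigma_i:\widehat R^+=(D/F)^+\to P/\xi_i$ from Lemma \ref{l:factor}. The ring
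$$R':=\widehat R\otimes_DP=P[z]/\mf{b}P[z]$$
is faithfully flat over $\widehat R$. Let $b_i\in P^{c-1}$ lift $\sigma_i(z)$. The element $\xi_i$ divides the nonzerodivisor $F$, so $g^{(i)}=(\xi_i,z-b_i)$ is a regular sequence of length $c$ in $P[z]$. The ideal it generates contains $\mf{b}$. Let $\eta_i\in R'$ be the image of $\det(f/g^{(i)})$. Choose an $R$-algebra map $T\to\widehat R^+$. By Lemma \ref{l:koszul} we have an $R$-linear map
$$T\longrightarrow\widehat R^+\xrightarrow{\ \sigma_i\ }P/\xi_i=P[z]/(g^{(i)})\xrightarrow{\ \cdot\,\eta_i\ }R'.$$
It sends $1$ to $\eta_i$, so $\eta_i\in\tau R'$ by \eqref{e:bc}. By faithful flatness, $\Delta\in\mf{t}$ will follow from the identity
\begin{equation}\label{e:interp}
\Delta=\sum_{i=1}^e\delta(\xi_i)\,\eta_i^p\qquad\text{in }R'/pR'.
\end{equation}

To prove \eqref{e:interp}, put $h_0=F$, and use Lemma \ref{l:proj}(2) to choose $h_\nu=sz_\nu-q_\nu\in\mf{b}$ with $q_\nu\in D$, for $1\leq\nu\leq c-1$. These $c$ elements generate $\mf{b}[1/s]$. So for some $t$ we can write $s^tf_j=\sum_\nu m_{j\nu}h_\nu$ in $D[z]$. Put $\mu=\det m$. Since $h_\nu\in(g^{(i)})$, the element $sb_{i\nu}-q_\nu$ is a multiple of $\xi_i$. Hence $h$ is obtained from $g^{(i)}$ by a triangular matrix with diagonal $F/\xi_i,s,\dots,s$. Computing $\det(s^tf/g^{(i)})$ in two ways gives
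\begin{equation}\label{e:eta}
s^{tc}\,\eta_i=\mu\,s^{c-1}\,(F/\xi_i)\qquad\text{in }R'.
\end{equation}
On the other hand, the row $(\delta f,(\partial f/\partial z_1)^p,\dots,(\partial f/\partial z_{c-1})^p)\in(\widehat R/p)^c$ depends $p$-linearly on $f\in\mf{b}$. The rows of $h_0,\dots,h_{c-1}$ form a triangular matrix with diagonal $\delta F,s^p,\dots,s^p$. Thus
\begin{equation}\label{e:Delta}
s^{tcp}\,\Delta=\mu^p\,s^{(c-1)p}\,\delta F\qquad\text{in }\widehat R/p.
\end{equation}
By \eqref{e:rules} we have $\delta F\equiv\sum_i\delta(\xi_i)(F/\xi_i)^p$ modulo $pP$. So \eqref{e:eta} and \eqref{e:Delta} give \eqref{e:interp} multiplied by $s^{tcp}$. Since $s$ is a nonzerodivisor on $\widehat R/p$, it is one on $R'/pR'$, and \eqref{e:interp} follows.

It remains to return to the original coordinates $x$ and the original $\delta$. Consider the mixed Jacobian matrix of $f_1,\dots,f_c$. Its minors not involving the first column lie in $\mf{t}$ by Proposition \ref{p:geom}. Denote the others by $\Delta_H$, where $H\subseteq\{1,\dots,N\}$ and $|H|=c-1$. By \eqref{e:chain}, changing the $\delta$-structure adds to the first column a combination of the other columns, modulo $p$. The chain rule therefore gives
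$$0\equiv\Delta\equiv\sum_Ha_H(\lambda)^p\,\Delta_H\pmod{\mf{t}},$$
where the $a_H(\lambda)\in k$ are the maximal minors of the first $c-1$ columns of $\lambda^{-1}$. These are linearly independent functions on $\mathrm{GL}_N(k)$, and $\lambda$ ranges over a dense open set. As $k$ is perfect, the vectors $(a_H(\lambda)^p)_H$ span the whole space. Hence every $\Delta_H$ lies in $\mf{t}$.
\end{proof}

\section{Symbolic powers over a regular base}

In this section we prove Theorem \ref{t:symb}. As in the plus closure argument sketched in \cite{HH02} and its development in \cite{Mur}, we apply a Brian\c{c}on--Skoda theorem to an $n$-th root. As in \cite{Tak} and \cite{Niu}, only $n-1$ Jacobian factors are spent on the failure of subadditivity, and the last one serves as a test element. We first prove a statement whose hypotheses are expressed by finitely many equations, so that the base ring can be changed.

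\begin{lemma}\label{l:main}
Let $R$ be a variety over $A$. Let $\mf{d}=\jac$, or let $R$ be normal and arithmetic and $\mf{d}=\Jac$. Let $J_1,\dots,J_t$ be ideals, each generated by $h$ elements, and let $u,w_1,\dots,w_t\in R$ satisfy $w_iu\in\overline{J_i^{(h+l)n}}$ for all $i$. Then
$$\mf{d}^n u\subseteq L^n,\qquad\text{where }L=\bigcap_i\,(J_i^{l+1}:w_i^\infty).$$
\end{lemma}

\begin{proof}
The formation of $L$ commutes with flat base change, so we can check the inclusion at each prime $\mf{m}$ of $R$.

\begin{claim}\label{cl:local}
The inclusion holds in $\sO=R_{\mf{m}}$ if $\sO$ is excellent of residue characteristic $p>0$.
\end{claim}

\begin{proof}[Proof of claim]
Let $\sO^+$ be the product of the rings $(\sO/\mf{p})^+$ over the minimal primes $\mf{p}$ of $\sO$, and let $B$ be its $p$-adic completion. Since $\sO$ is equidimensional, $B$ is a perfectoid big Cohen--Macaulay algebra by Theorem \ref{t:known}(2). Choose $v\in\sO^+$ with $v^n=u$. Then $w_iv$ is integral over $J_i^{h+l}\sO[v]$. Theorem \ref{t:known}(3), applied to the rings $(\sO/\mf{p})[v]$, gives
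\begin{equation}\label{e:skoda}
w_iv\in J_i^{l+1}B\qquad\text{for all }i.
\end{equation}
Tensor the injection $R/L\to\bigoplus_i(R/J_i^{l+1})[1/w_i]$ with $B$. By \eqref{e:skoda}, the class of $v$ lies in the kernel of the resulting map. So Proposition \ref{p:tor} shows that $\mf{d}v\subseteq LB$. For $a_1,\dots,a_n\in\mf{d}$ we get
\begin{equation}\label{e:prod}
a_1\cdots a_{n-1}u=v\,(a_1v)\cdots(a_{n-1}v)\in L^{n-1}\,vB.
\end{equation}

Let $E$ be the injective hull of the residue field of $\sO$. The ring $\sO^+$ is a filtered union of finite extensions of $\sO$, and each of these is a localization of a finite extension of $R$. By Theorem \ref{t:split}, $a_n$ kills the kernel of $E\to E\otimes\sO^+=E\otimes B$. Since $E$ is injective, multiplication by $a_n$ on $E$ factors through this map. By adjunction we obtain an $\sO$-linear map
$$\phi:B\longrightarrow\Hom_{\sO}(E,E)=\widehat\sO\qquad\text{with }\phi(1)=a_n,$$
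where $\widehat\sO$ is the $\mf{m}$-adic completion. By \eqref{e:skoda}, $w_i\phi(vB)\subseteq J_i^{l+1}\widehat\sO$ for all $i$, and so $\phi(vB)\subseteq L\widehat\sO$. Applying $\phi$ to \eqref{e:prod} gives $a_1\cdots a_nu\in L^n\widehat\sO\cap\sO=L^n\sO$.
\end{proof}

Suppose first that $\mf{d}=\jac$. If $A$ is finitely generated over $\nZ$, Claim \ref{cl:local} applies at every maximal ideal of $R$ and proves the lemma. In general, to check the inclusion at $\mf{m}$ we may replace $A$ by its completion at $\mf{m}\cap A$, by faithful flatness. Then $R$ is excellent, and we are done if $\mf{m}$ has positive residue characteristic.

Otherwise $A$ contains $\mathbb{Q}$. By Popescu's theorem \cite[Tag 07GC]{Stacks}, $A$ is a filtered colimit of smooth $\nZ$-algebras, which we may take to be domains. Choose $g\in A[x]$ such that $g$ is a nonzerodivisor on $R$ and $R[1/g]$ is smooth of relative dimension $N-c$. There are a member $A_0$ of the system and an ideal $\mf{a}_0\subseteq A_0[x]$ generating $\mf{a}$ with the following properties:
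\begin{itemize}
\item[(1)] the elements $g$, $u$, $w_i$, the generators of the $J_i$, and the equations of integral dependence in the hypothesis all descend to $A_0[x]/\mf{a}_0$;
\item[(2)] $(A_0[x]/\mf{a}_0)[1/g]$ is smooth over $A_0$ of relative dimension $N-c$.
\end{itemize}
Let $R_0$ be the image of $A_0[x]$ in the ring in (2). It is a variety over $A_0$, and it maps to $R$ because $R\subseteq R[1/g]$. We have $\mf{j}_{R_0/A_0}R=\jac$, and the ideal $L$ formed in $R_0$ maps into the one formed in $R$. The lemma is already known for $R_0$, so it holds for $R$.

Finally let $R$ be normal and arithmetic and $\mf{d}=\Jac$. At primes of positive residue characteristic Claim \ref{cl:local} applies. At the other primes $\Jac$ and $\jac$ agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:symb}]
Replacing $R$ by a polynomial ring over $R$ in one variable, we may assume that the associated primes of $I$ have infinite residue fields. This does not change $h$, and the symbolic powers are replaced by their extensions \cite[Discussion 2.3]{HH02}, as are $\jac$ and $\Jac$.

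Let $\mf{p}_1,\dots,\mf{p}_t$ be the associated primes. For each $i$ choose an ideal $J_i\subseteq I$, generated by $h$ elements, such that $J_iR_{\mf{p}_i}$ is a reduction of $IR_{\mf{p}_i}$. If $u\in I^{(hn+ln)}$, then $u$ is integral over $J_i^{(h+l)n}R_{\mf{p}_i}$. So there is $w_i\notin\mf{p}_i$ with $w_iu\in\overline{J_i^{(h+l)n}}$. We have
$$\bigcap_i\,(J_i^{l+1}:w_i^\infty)\subseteq\bigcap_i\,(I^{l+1}R_{\mf{p}_i}\cap R)=I^{(l+1)},$$
and Lemma \ref{l:main} gives the result.
\end{proof}

The case $n=t=1$, $w_1=1$ of Lemma \ref{l:main} is a Brian\c{c}on--Skoda theorem. For $\jac$ it goes back to \cite{LS}. For $\Jac$ it gives an explicit multiplier in place of the unspecified power of the ideal of the singular locus in \cite[Corollary 4.2]{MSTWW}.

\begin{corollary}
Let $R$ be a normal arithmetic variety and let $J$ be an ideal generated by $h$ elements. Then $\Jac\cdot\overline{J^{h+l}}\subseteq J^{l+1}$ for all $l\geq0$.
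\end{corollary}

\begin{remark}
(1) Let $f=xy-pz$ and $R=\nZ[x,y,z]/(f)$. The ideal $\mf{j}_{R/\nZ}=(p,x,y)$ defines a line, although $R$ has a single singular point. In $R$ one has $\delta f=(p^{p-1}-1)z^p$, so $\Jac=(p,x,y,z^p)$. Thus $(p,x,y,z^p)^n\,I^{(hn)}\subseteq I^n$ for every ideal $I$ of $R$.

(2) The exponent of $\jac$ in Theorem \ref{t:symb} cannot be lowered below $n-1$. Take $R=A[x,y,z]/(xy)$ and the height one prime $I=(x,z)$. Then $\jac=(x,y)$ and $x\in I^{(n)}$ for all $n$, while $x^m\cdot x\in I^n$ only for $m\geq n-1$. We do not know whether $n-1$ always suffices.

(3) Normality enters the statements on $\Jac$ only through the projection of Lemma \ref{l:proj} and its use in the proof of Theorem \ref{t:split}. Proposition \ref{p:tor} and Corollary \ref{c:subadd} do not need it. We have not determined whether it can be dropped from the two theorems.
\end{remark}

\end{document}
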